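\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lt}{\otimes^{L}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rlim}{Rlim}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ind}{Ind}
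\DeclareMathOperator{\Fr}{Fr}

\title{Cartier theory for higher displays}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Over any ring $R$ in which $p$ is nilpotent, we show that the Nygaard filtration is an equivalence between complete complexes over the Cartier--Raynaud ring of $R$ and $p$-complete gauges over the Witt frame. Coherent complexes correspond to perfect gauges. In particular, every higher display comes from a unique coherent complex. For a perfect field this is a theorem of Ekedahl, and in weights $0$ and $1$ it yields the Zink--Lau classification of formal $p$-divisible groups. As applications we construct higher Artin--Mazur formal groups for families of Hodge--Witt varieties, and we prove the Hodge--Witt decomposition for every smooth proper family with ordinary fibres over a noetherian base.
\end{abstract}

\section{Introduction}

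Let $R$ be a ring in which the prime $p$ is nilpotent, and let $W=W(R)$. By a theorem of Zink \cite{Zin02} and Lau \cite{Lau08}, nilpotent displays over $R$ classify formal $p$-divisible groups or, what is the same, their Cartier modules. Langer and Zink \cite{LZ07} introduced displays of arbitrary weight. In \cite{LZ07} and in the work of Gregory and Langer \cite{GL17}, such higher displays were found on the crystalline cohomology of suitable smooth projective $R$-schemes, by means of the Nygaard filtration of the relative de Rham--Witt complex. Two basic questions remained. What does a higher display classify? And how much of de Rham--Witt cohomology does it remember? We answer both: a higher display classifies a system of complexes of Cartier modules linked by a differential $d$, and at the level of complexes nothing is forgotten.

The \emph{Cartier--Raynaud ring} $\cR$ of $R$ is the graded ring generated by $W$, $F$, $V$ in grading $0$ and $d$ in grading $1$, with the relations ($a\in W$)
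\begin{gather*}
Fa={}^{F}\!a\,F,\qquad aV=V\,{}^{F}\!a,\qquad VaF={}^{V}\!a,\qquad FV=p,\\
da=ad,\qquad d^2=0,\qquad FdV=d .
\end{gather*}
Its part of grading $0$ is the uncompleted Cartier ring $\EE$. A \emph{Cartier complex} is an object $Q$ of $D(\EE)$. It is \emph{complete} if $\Rlim(Q,V)=0$. A \emph{Raynaud complex} is an object $M=\bigoplus M^i$ of the derived category of graded left $\cR$-modules with $M^i=0$ for almost all $i$. It is \emph{complete} if every $M^i$ is. Put $\cR_1=\cR/(V\cR+dV\cR)$. We call $M$ \emph{coherent} if it is complete and $\cR_1\Lt_{\cR}M$ is a perfect complex of graded $R$-modules.

For $r\in\ZZ$, let $\cN^rM$ be the total complex of
\[
\cdots\xrightarrow{d}(M^{r-2})_{[F]}\xrightarrow{d}(M^{r-1})_{[F]}\xrightarrow{dV}M^{r}\xrightarrow{d}M^{r+1}\xrightarrow{d}\cdots ,
\]
where $[F]$ denotes restriction of scalars along the Frobenius of $W$. Then $S=\bigoplus_r\cN^rW$ is the graded ring of Lau's Witt frame \cite{Lau18}, and $\cN(M)=\bigoplus_r\cN^rM$ is a \emph{gauge} over it (Appendix, Def.~\ref{gauge} and \ref{nygaard}). A gauge $N=\bigoplus N_r$ is a complex of graded $S$-modules with a Frobenius structure. It has an underlying $W$-complex $N^\tau$, canonical maps $\tau_r:N_r\to N^\tau$, and divided Frobenius maps $\varphi_r:N_r\to N^\tau$. It is \emph{perfect} if it is a perfect complex over $S$. Displays are the gauges that consist of one finite projective $S$-module in degree $0$. We write $Z_r(N)$ for the homotopy limit of
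\[
N_r\xrightarrow{\varphi_r}N^\tau\xleftarrow{\tau_r}N_r\xrightarrow{\varphi_r}N^\tau\xleftarrow{\tau_r}\cdots .
\]
Our main result is the following.

\begin{Theorem}\label{main}
\

(a) The functor $\cN$ is an equivalence from complete Raynaud complexes to $p$-complete gauges. The complex $M$ corresponding to $N$ has components
\[
M^i=\cone\bigl(Z_{i+1}(N)\to Z_i(N)\bigr)[i].
\]

(b) There are natural isomorphisms $(\cN(M)\Lt_SR)_r\cong(\cR_1\Lt_{\cR}M)^r[-r]$, and $\cN$ restricts to an equivalence from coherent complexes to perfect gauges. Displays correspond to the coherent complexes for which each $(\cR_1\Lt_{\cR}M)^r$ is a projective module in degree $-r$. A perfect gauge with weights in $[a,b]$ comes from a complex with gradings in $[a,b]$.
\end{Theorem}

\begin{Remark*}
When $R$ is a perfect field, this is Ekedahl's equivalence (\cite{Eke86}, II.4.7 and II.5.3) for the coherent complexes of Illusie and Raynaud \cite{IR83}. That case was recently revisited by Yang \cite{Yan26} and by Zhang \cite{Zha26}. Zhang also treats tensor products, which we do not consider. An absolute variant, which describes prismatic $F$-gauges on $\ZZ_p$ as modules over a graded $E_1$-algebra, appears in \cite{JS26}. For imperfect $R$, displays differ from prismatic $F$-gauges, the ring $W$ is in general neither noetherian nor $p$-torsion free, and the structure theory of \cite{IR83} is not available. The shape of the inverse functor is suggested by the description of $\mathrm{TR}$ as an iterated fibre product, which also underlies \cite{Zha26}. We were further guided by the equivalences of Kaledin \cite{Kal10} and Antieau--Nikolaus \cite{AN21}. Our proof is algebraic and uses none of these results.
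\end{Remark*}

The second theorem takes a gauge apart into pieces that come from Cartier theory. For a Cartier complex $Q$, let $\cP(Q)$ be the $p$-completion of $\cN(\cR\Lt_{\EE}Q)$.

\begin{Theorem}\label{slopes}
\

(a) The functor $\cP$ is fully faithful on complete Cartier complexes. Every $p$-complete gauge $N$ has a unique increasing filtration with $\Fil_i=0$ for $i\ll0$, such that $N/\Fil_i$ has level $\geq i+1$ and
\[
\Fil_i/\Fil_{i-1}\cong\cP(Q_i)(-i)[-i]
\]
for complete Cartier complexes $Q_i$. If $N$ is perfect, this filtration commutes with $p$-completed base change along any map $R\to R'$.

(b) The functor $\cP$ induces an equivalence from Cartier modules of formal $p$-divisible groups to nilpotent displays with weights in $\{0,1\}$. Its inverse is Zink's functor $BT$.
\end{Theorem}

\begin{Remark*}
That $BT$ is an equivalence is the theorem of Zink and Lau. We include a proof because it shows that their theorem is the first case of Theorem \ref{main}, and because it gives a closed formula for the display of a formal group. No crystals or deformation theory are needed. Part (a) is a counterpart of Katz's slope filtrations \cite{Kat79} that requires no hypothesis on Newton or Hodge polygons.
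\end{Remark*}

We turn to geometry. For $X$ smooth and proper over $R$, put $M(X)=R\Gamma(X,W\Omega^\bullet_{X/R})$, viewed as a Raynaud complex, and $N(X)=\cN(M(X))$. The cohomology of $N(X)^\tau$ is $H^*_{\cris}(X/W(R))$ by \cite{LZ04}, Theorem 3.5. Let $Q_i$ be the Cartier complexes attached to $N(X)$ by Theorem \ref{slopes}(a).

\begin{Theorem}\label{geometry}
\

(a) The complex $M(X)$ is coherent, with $(\cR_1\Lt_{\cR}M(X))^i=R\Gamma(X,\Omega^i_{X/R})$, and the perfect gauge $N(X)$ commutes with base change. Thus relative Hodge--Witt cohomology, with $F$, $V$ and $d$, is a functor of the perfect gauge $N(X)$.

(b) Let $R$ be noetherian. Assume that for all $i,j$ the module $H^j(X_s,W\Omega^i)$ is free of finite rank over $W(k(s))$, with rank independent of the geometric point $s$. Then $H^j(Q_i)$ is the Cartier module of a formal $p$-divisible group $\Phi^{i,j}$ over $R$. These groups commute with base change. The Cartier module of $\Phi^{i,j}_s$ is $H^j(X_s,W\Omega^i)$, and that of $\Phi^{0,j}$ is $H^j(X,W\mathcal{O}_X)$. If all $H^n_{\cris}(X/W(R))$ are projective, then $H^n(N(X))$ is a display, and it has a canonical filtration by subdisplays whose $i$-th quotient is the display of $\Phi^{i,n-i}$ twisted by $(-i)$.

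(c) Let $R$ be noetherian, and assume that the geometric fibres of $X$ are ordinary. Then $M(X)$ is the direct sum of its components $R\Gamma(X,W\Omega^i_{X/R})$, with $d=0$. Each component is a perfect $W$-complex on which the linearization of $F$ is an isomorphism. In particular the slope spectral sequence degenerates at $E_1$, and
\[
H^n_{\cris}(X/W(R))=\bigoplus_{i+j=n}H^j(X,W\Omega^i_{X/R}),
\]
compatibly with the Nygaard filtration and the divided Frobenius maps.
\end{Theorem}

\begin{Remark*}
Part (a) is the derived form of the display structures of \cite{LZ07} and \cite{GL17} that we need in order to apply Theorem \ref{main}. The groups $\Phi^{0,j}$ have the Cartier modules of the formal groups of Artin and Mazur \cite{AM77}, which see the slopes in $[0,1)$. The group $\Phi^{i,j}$ does the same for the slopes in $[i,i+1)$. For K3 surfaces, compare \cite{NO85}. If $R$ is artinian local, the hypothesis of (b) says that the geometric closed fibre is Hodge--Witt with torsion-free crystalline cohomology (\cite{IR83}, IV.4.5). Over a perfect field, (c) is due to Illusie and Raynaud. Gregory and Langer \cite{GL20} proved it over artinian rings, for schemes of dimension $<p$ that lie in a family over a smooth $W(k)$-base with locally free Hodge cohomology and degenerate Hodge--de Rham spectral sequence. We need none of these conditions, and torsion is allowed.
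\end{Remark*}

From \cite{LZ04} we use \'etale base change and the basic Witt differentials of a polynomial algebra. The appendix contains the definitions of gauges and displays, and the facts on completions and formal groups to which we refer. Derived categories are regarded as stable $\infty$-categories. We say \emph{grading} for $\cR$-modules, \emph{weight} for $S$-modules, and \emph{degree} for complexes.

\section{Proof of the theorems}

Everything rests on the computation of the gauge of the free module $\cR$. The defining relations imply $dF=pFd$ and $Vd=pdV$. Hence $\cR^i=0$ for $i\geq2$, and
\begin{equation}\label{normal}
\EE=\bigoplus_{m>0}V^mW\oplus\bigoplus_{n\geq0}WF^n,\qquad
\cR^1=\bigoplus_{m>0}dV^mW\oplus\bigoplus_{n\geq0}WF^nd .
\end{equation}
Indeed, the relations show that these terms span. Applied to the Teichm\"uller element $[T]\in W\Omega^0_{R[T]/R}$ they give distinct basic Witt differentials. So the sums are direct and each term is a copy of $W$, by \cite{LZ04}, Theorem 2.8. It follows that
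\begin{equation}\label{R1}
\cR_1=\bigoplus_{n\geq0}(RF^n\oplus RF^nd).
\end{equation}

\begin{Proposition}\label{free}
The gauge $\cN(\cR)$ is isomorphic to the complex of free $S$-modules
\[
K=\bigoplus_{n\geq0}\bigl[Sx_n\to Sy_n\bigr],\qquad x_n\mapsto p^nty_n,
\]
where $x_n$ has degree and weight $0$, $y_n$ has degree and weight $1$, and $\varphi(x_n)=x_{n+1}$, $\varphi(y_n)=y_{n+1}$. Right multiplication by $V$ is locally nilpotent on the cohomology of $\cN(\cR)$.
\end{Proposition}

\begin{proof}
Give $F$ the \emph{index} $1$, $V$ the index $-1$, and $W$ and $d$ the index $0$. On the terms of $\cN(\cR)$ that carry the twist $[F]$, lower the index by one. Then the differential and the action of $S$ preserve the index, so the $S$-complex $\cN(\cR)$ is the direct sum of its parts of index $n\in\ZZ$.

For $n=-m<0$, this part is
\[
V^mW\xrightarrow{d}dV^mW,\qquad V^{m-1}W\xrightarrow{dV}dV^mW,\qquad V^{m-1}W\xrightarrow{d}dV^{m-1}W
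\]
in weights $\leq0$, $1$ and $\geq2$ respectively. It is acyclic by \eqref{normal}.

For $n\geq0$, the term of degree $0$ is $WF^n$ in weights $\leq0$ and $WF^{n+1}$ in weights $\geq1$. It is therefore free over $S$ on $x_n=F^n$. In the same way the term of degree $1$ is free on $y_n=F^nd$, taken in weight $1$. The differential comes from $dF^n=p^nF^nd$. Since $ux_n=F^{n+1}$ and $uy_n=F^{n+1}d$, the map $\varphi$ is as stated. Finally, right multiplication by $V$ lowers the index, so it moves every element into the acyclic part after finitely many steps.
\end{proof}

For a gauge $N$, we use the model
\[
Z_r(N)=\fib\Bigl(\prod_{n\geq0}N_r\to\prod_{n\geq0}N^\tau,\quad (z_n)\mapsto(\varphi_rz_n-\tau_rz_{n+1})\Bigr).
\]
We have $\cN(\cR(-i))\cong K(-i)[-i]$. Evaluating maps on the $x_n$ and $y_n$ in formula \eqref{hom}, we obtain
\begin{equation}\label{T}
T^i(N):=\RHom\bigl(\cN(\cR(-i)),N\bigr)=\cone\bigl(Z_{i+1}(N)\to Z_i(N)\bigr)[i].
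\end{equation}
The arrow is $p^nt$ on the $n$-th factor of the first product and $p^{n+1}$ on the $n$-th factor of the second. If $\tau_r$ is a quasi-isomorphism, then so is the projection $Z_r(N)\to N_r$, $z\mapsto z_0$. If $\varphi_r$ is a quasi-isomorphism, then $Z_r(N)=\Rlim(N_r,\varphi_r^{-1}\tau_r)$.

\subsection{Proof of Theorem \ref{main}(a)}

Complete Cartier complexes are $p$-complete (Remark \ref{complete}), so $\cN$ sends complete complexes to $p$-complete gauges.

\begin{Lemma}\label{orth}
Let $N$ be a gauge of level $\geq B$, and let $N'$ be a $p$-complete gauge of level $\leq B-1$. Then $\RHom(N,N')=0$.
\end{Lemma}

\begin{proof}
As an $S$-complex, $N$ is generated under colimits and shifts by the $S(-j)$ with $j\geq B$. Checking on these generators, we see that
\[
\RHom_S(N,N'')\to\RHom_W(N^\sigma,N''^\sigma)
\]
is an isomorphism whenever $N''$ has level $\leq B$. This applies to both $N'$ and $N'(-1)$. In particular $f\mapsto\varphi' f^\sigma$ is an isomorphism in \eqref{hom}. The map $t:N'\to N'(-1)$ induces $p$ on $(-)^\sigma$ and an isomorphism on $(-)^\tau$. So $f\mapsto f^\tau\varphi$ factors through composition with $t$, and is thus divisible by $p$. The two complexes in \eqref{hom} are $p$-complete, so the difference of the two maps is an isomorphism by Remark \ref{complete}.
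\end{proof}

\emph{Full faithfulness.} We prove more generally that
\begin{equation}\label{ff}
\RHom_{\cR}(M,M')\xrightarrow{\ \sim\ }\RHom(\cN(M),\cN(M'))
\end{equation}
for every Raynaud complex $M$ and every complete $M'$. Choose $a$ and $B$ such that both have gradings in $[a,B-2]$. The category of complexes with gradings in $[a,B]$ is generated under colimits and shifts by $\EE(-B)$ and the $\cR(-i)$ with $a\leq i<B$, and $\cN$ preserves colimits on it. So we may assume that $M$ is one of these generators. For $M=\EE(-B)$ both sides vanish, the right side by Lemma \ref{orth}.

For $M=\cR(-i)$ we may twist so that $i=0$. Filtering $M'$ by the subcomplexes $M'^{\geq j}$, we may assume that $M'=Q(-j)$ is a complete Cartier complex placed in grading $j$. Put $N=\cN(Q)(-j)$, which is a shift of $\cN(M')$. For $r\leq j$ the map $\tau_r$ is the identity, so $Z_r(N)\cong Q$. For $r>j$ we have $\varphi_r=\mathrm{id}$ and $\tau_r=p^{r-j-1}V$, so $Z_r(N)=0$ by completeness.

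If $j<0$, both terms in \eqref{T} vanish. If $j>0$, the arrow between them is the identity of $Q$. So both sides of \eqref{ff} vanish for $j\neq0$. If $j=0$, then $T^0(N)=Z_0(N)$, and \eqref{ff} is the map $q\mapsto(F^nq)_n$. This is a section of the quasi-isomorphism $z\mapsto z_0$, which proves \eqref{ff}.

\emph{Essential surjectivity.} Let $N$ be $p$-complete of level $[a,b]$, and put $B=b+2$. The restriction of $\cN$ to complexes with gradings in $[a,B]$ preserves colimits, so it has a right adjoint. Let $M$ be the value of this adjoint on $N$. Then $M^i=T^i(N)$ for $a\leq i<B$, and $M^B=\RHom(\cN(\EE(-B)),N)$. By Lemma \ref{orth}, $M$ has gradings in $[a,b]$.

The operator $V$ on $M^i$ is induced by right multiplication by $V$ on $\cR(-i)$. Hence
\[
\Rlim(M^i,V)=\RHom\bigl(\varinjlim\cN(\cR(-i)),N\bigr),
\]
and the colimit is zero by Proposition \ref{free}. So $M$ is complete.

Let $C$ be the cone of the counit $\cN(M)\to N$. It is $p$-complete of level $[a,b+1]$, and \eqref{ff} shows that $T^i(C)=0$ for $a\leq i\leq b+1$. We claim that if $C$ has level $\geq i$ and $T^i(C)=0$, then $C$ has level $\geq i+1$.

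Indeed, in this case $Z_i(C)\cong C_i\cong C^\tau$. So the vanishing of $T^i(C)$ says that
\[
Z_{i+1}(C)\to C^\tau,\qquad z\mapsto\tau_{i+1}z_0,
\]
is a quasi-isomorphism. Separating $z_0$ from $(z_1,z_2,\dots)$ writes $Z_{i+1}(C)$ as the homotopy fibre product of $\varphi_{i+1}:C_{i+1}\to C^\tau$ with this same map. It follows that $z\mapsto z_0$ is a quasi-isomorphism $Z_{i+1}(C)\to C_{i+1}$. Hence $\tau_{i+1}$ is a quasi-isomorphism, which is the claim.

By induction $C$ has level $\geq b+2$. Since $C$ also has level $\leq b+1$, the isomorphism $t:C_{b+2}\to C_{b+1}$ is multiplication by $p$ on $C^\sigma$. By $p$-completeness $C^\sigma=0$, and therefore $C=0$. \qed

\medskip
The proof shows that a $p$-complete gauge has level $\geq a$ exactly when its Raynaud complex has gradings $\geq a$.

\subsection{Proof of Theorem \ref{main}(b)}

We first compare the two reductions, for an arbitrary Raynaud complex $M$. Fix $r$, and choose $a$ and $B>r$ such that $M$ has gradings in $[a,B]$. Replace $M$ by a K-projective complex built from $\EE(-B)$ and the $\cR(-i)$ with $a\leq i<B$. Such a complex computes $(\cR_1\Lt_{\cR}M)^r$, because $\EE(-B)$ has a free resolution in gradings $\geq B$. The projections
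\begin{equation}\label{proj}
\cN^jM\to\bigl(M^j/(VM^j+dVM^{j-1})\bigr)[-j]
\end{equation}
are chain maps, and together they are linear over $S\to R$. They induce a natural map
\[
(\cN(M)\Lt_SR)_r\to(\cR_1\Lt_{\cR}M)^r[-r].
\]
Both sides commute with colimits. They vanish on $\EE(-B)$, whose gauge has level $\geq B$. They agree on $\cR(-i)$ by Proposition \ref{free} and \eqref{R1}. So the map is an isomorphism.

Next we need a form of Nakayama's lemma. For $n\geq2$, let $S^{(n)}$ be the quotient ring of $S$ with $W_n(R)$ in weights $\leq0$ and $W_{n-1}(R)$ in weights $\geq1$.

\begin{Lemma}\label{nak}
Let $S'$ be $S$ or $S^{(n)}$, and let $\bar R$ be the quotient of $R$ by a nilpotent ideal. Let $N$ be a $p$-complete complex of graded $S'$-modules of finite level, and put $\bar N=N\Lt_{S'}\bar R$.

(i) If $\bar N\in D^{\leq e}$, then $N\in D^{\leq e}$. In particular $\bar N=0$ implies $N=0$.

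(ii) If $\bar N$ is perfect with weights in $[a,b]$, then $N$ is represented by a bounded complex $L$ of finite projective modules generated in weights in $[a,b]$. If the cohomology of $\bar N$ is projective, we can arrange that $L\otimes\bar R$ has zero differential.

(iii) Let $(N^{(n)})$ be a tower of complexes of finite level over the rings $S^{(n)}$, with $N^{(n+1)}\Lt S^{(n)}\cong N^{(n)}$. If their common reduction to $R$ is perfect, then $\Rlim N^{(n)}$ is perfect over $S$ and has the same reduction.
\end{Lemma}

\begin{proof}
(i) The hypothesis gives $N\Lt A\in D^{\leq e}$ for every graded $\bar R$-module $A$, hence for every graded $R$-module. Now let $A$ be an $S'$-module killed by $t$ and concentrated in weights $\geq0$. The parts $A_{\geq m}$ are submodules, and their successive quotients are $R$-modules. If $N$ has level $\geq c$, then $(N\Lt A_{\geq m})_r=0$ for $m>r-c$. So again $N\Lt A\in D^{\leq e}$.

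This applies to the kernel and cokernel of $t:S'(1)\to S'$. Hence the cone of $t:N_{r+1}\to N_r$ lies in $D^{\leq e}$ for all $r$. For large $r$ this is the cone of $p$ on $N_r$, so $N_r\in D^{\leq e}$ by $p$-completeness. Descending induction on $r$ gives (i).

(ii) Let $\bar N$ have Tor-amplitude in $[c,e]$. By (i), $H^e(N)$ surjects onto the finite module $H^e(\bar N)$. Choose a finite projective $L^e$, generated in weights in $[a,b]$, and a map $L^e[-e]\to N$ such that $L^e\otimes\bar R\to H^e(\bar N)$ is surjective. If $H^e(\bar N)$ is projective, as it is when $c=e$, choose this map bijective. That is possible because finite projective $\bar R$-modules lift to $W$. The reduction of the cone has Tor-amplitude in $[c,e-1]$, and vanishes if $c=e$. We conclude by induction on $e-c$ and by (i).

(iii) Put $N=\Rlim N^{(n)}$, and let the common reduction have Tor-amplitude in $[c,e]$. By (i) all $N^{(n)}$ lie in $D^{\leq e}$, so the maps $H^e(N^{(n+1)})\to H^e(N^{(n)})$ are surjective. Thus $H^e(N)$ surjects onto $H^e$ of the reduction, and we can choose $L^e[-e]\to N$ as in (ii). The cones of the maps $L^e\otimes S^{(n)}[-e]\to N^{(n)}$ form a tower of the same kind, whose limit is the cone of $L^e[-e]\to N$. The same induction applies.
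\end{proof}

Perfect gauges are $p$-complete. So Lemma \ref{nak}(ii) and the comparison above show that a complete $M$ is coherent if and only if $\cN(M)$ is perfect. They also give the description of displays.

Finally, let $N$ be perfect with weights in $[a,b]$, represented by $L$ as in (ii). Then $N$ has level $\geq a$, and it remains to show that $Z_r(N)=0$ for $r>b$. For such $r$ we have $L_r=L^\sigma$. If $x$ is a generator of weight $j$ and $\xi\in W$, then $\tau_r$ sends $\xi x\in L^\sigma$ to $p^{r-j-1}\,{}^V\!\xi\,x\in L^\tau$. A homotopy inverse $\psi$ of $\varphi$ can be chosen $W$-linear. Hence $\psi\tau_r$ maps $(V^nW)L^\sigma$ into $(V^{n+1}W)L^\sigma$. The terms of $L^\sigma$ are complete for this filtration, so $Z_r(N)=\Rlim(L^\sigma,\psi\tau_r)=0$. \qed

\subsection{Proof of Theorem \ref{slopes}(a)}

Let $\Ind Q$ be the complete Raynaud complex with $\cN(\Ind Q)=\cP(Q)$. It has gradings $\geq0$. For complete $M$, formula \eqref{ff} gives
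\begin{equation}\label{adj}
\RHom_{\cR}(\Ind Q,M)=\RHom_{\cR}(\cR\Lt_{\EE}Q,M)=\RHom_{\EE}(Q,M^0).
\end{equation}
Take for $M$ a complete Cartier complex $Q'$ in grading $0$. The left side is then $\RHom_{\EE}((\Ind Q)^0,Q')$. So $Q\to\widehat Q:=(\Ind Q)^0$ is universal among maps to complete Cartier complexes, and $\cP(Q)=\cP(\widehat Q)$. If $Q$ is complete, then $\widehat Q=Q$, and \eqref{adj} shows that $\cP$ is fully faithful.

By \eqref{adj}, $\cP(Q)$ is left orthogonal to all $p$-complete gauges of level $\geq1$. If $M$ is complete with gradings $\geq0$, the counit $\Ind(M^0)\to M$ is an isomorphism in grading $0$, so its cone has gradings $\geq1$. Hence every $p$-complete gauge $N$ of level $\geq0$ sits in a unique triangle
\begin{equation}\label{sod}
\cP(Q)\to N\to N',\qquad N'\text{ of level}\geq1 .
\end{equation}
Moreover, $N'=0$ exactly when $N$ is left orthogonal to all $p$-complete gauges of level $\geq1$. Twisting and iterating \eqref{sod} gives the filtration and its uniqueness.

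Let $R\to R'$ be a ring map, and mark the corresponding rings with a prime. The natural map
\[
\cN(\cR\Lt_{\EE}Q)\Lt_SS'\to\cN(\cR'\Lt_{\EE}Q)
\]
is an isomorphism for $Q=\EE$ by Proposition \ref{free}, hence for all $Q$. So the completed base change of $\cP(Q)$ is $\cP(\EE'\Lt_{\EE}Q)$. If $N$ is perfect, it follows that the completed base changes of $N$, $\Fil_i$ and $N/\Fil_i$ all have finite level. Base change preserves the property of having level $\geq i+1$, so the compatibility follows from uniqueness. \qed

\medskip
We record two consequences. Put
\[
\UU=\cR_1^1=\bigoplus_{n\geq0}Re_n,\quad e_n=F^nd,\qquad \omega(Q)=\UU\Lt_{\EE}Q,
\]
and let $Q/V=(\EE/V\EE)\Lt_{\EE}Q$, which is the cone of $V$ on $Q$. As $p$ is nilpotent in $R$, $p$-completion does not change the reduction of a gauge. So by Theorem \ref{main}(b),
\begin{equation}\label{hodgeP}
\cP(Q)\Lt_SR=Q/V\ \oplus\ \omega(Q)(-1)[-1].
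\end{equation}
Both summands commute with base change. We also get $\widehat Q/V=Q/V$. A map of complete complexes that is an isomorphism modulo $V$ is an isomorphism. Therefore $\cP$ and $\omega$ invert every map that is an isomorphism modulo $V$.

Secondly, let $M$ be complete with gradings $\geq i$, and suppose that $\Ind(M^i)$ is concentrated in grading $0$. Then the counit is a section of $M\to M^i(-i)$, and so
\begin{equation}\label{split}
M=M^i(-i)\oplus M^{>i}.
\end{equation}

\subsection{Proof of Theorem \ref{slopes}(b)}

Let $P$ be a nilpotent display with weights in $\{0,1\}$ (Remark \ref{zink}), and let $N$ be $p$-complete of level $\geq1$. We show that $\RHom(P,N)=0$.

Put $H=H^j(N_0)=H^j(N_1)$. It carries the Frobenius-linear endomorphisms $\varphi_1$ and $\varphi_0=p\varphi_1$. Both complexes in \eqref{hom} have $j$-th cohomology $\Hom_W(P_0,H)$, and the map between them becomes $\theta-1$, where
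\[
\theta(f)=\varphi_1^\sharp\circ(1\otimes f)\circ V^\sharp
\]
and $\varphi_1^\sharp$ is the linearization of $\varphi_1$. Some iterate $V^{n\sharp}$ vanishes modulo $VW+pW$. Frobenius maps this ideal into $pW$, so $V^{(n+1)\sharp}$ is divisible by $p$, and so is $\theta^{n+1}$. By Remark \ref{complete}, $1-\theta^{n+1}$ is bijective. Hence $1-\theta$ is bijective, as required.

By \eqref{sod}, $P=\cP(Q)$ for a complete $Q$. By \eqref{hodgeP}, $Q/V$ is a finite projective module in degree $0$. So $Q=\Rlim Q/V^n$ is the Cartier module of a formal Lie group. For another such module $Q'$, the group $\Hom_{\EE}(Q,Q')=\Hom(P,\cN(Q'))$ consists of the $W$-linear maps $f:P_0\to Q'$ with
\[
f(\varphi_0x)=Ff(x),\qquad f(ty)=Vf(\varphi_1y)\qquad(x\in P_0,\ y\in P_1).
\]
This is the universal property of the Cartier module of $BT(P)$, which is a $p$-divisible group (Remark \ref{zink}).

Conversely, let $Q$ be the Cartier module of a formal $p$-divisible group $G$. We claim that $\omega(Q)[-1]$ is a finite projective module in degree $0$. For any $R\to R'$, the map from $\EE'\Lt_{\EE}Q$ to the Cartier module of $G_{R'}$ is an isomorphism modulo $V$. So we may reduce modulo $p$ and localize, and assume that $pR=0$ and that $Q/VQ$ is free of rank $g$. The right action of $\EE$ on $\UU$ is then
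\begin{equation}\label{U}
e_nV=e_{n-1},\qquad e_nF=0,\qquad e_na=a_0^{p^n}e_n,
\end{equation}
where $e_{-1}=0$ and $a_0$ is the image of $a\in W$ in $R$.

The structure equations of a $V$-basis $(m_i)$ give a resolution $0\to\widehat\EE^g\to\widehat\EE^g\to Q\to0$. The first map is right multiplication by $F-c$, with $c=\sum V^n[c_n]$ a matrix. As $\omega(\widehat\EE)=\UU$, we get
\[
\omega(Q)=[\UU^g\to\UU^g]\qquad\text{in degrees }-1,0.
\]
The relative Frobenius $G\to G^{(p)}$ sends $m_i$ to $Vm_i^{(p)}$, and $(F-c)V=V(F-c^{(p)})$. So its $n$-th iterate acts on both terms of this complex by right multiplication by $V^n$. By \eqref{U} this map is surjective, with finite free kernel. Thus the fibre of $\omega(Q)\to\omega(Q^{(p^n)})$ is a complex of finite free modules in degrees $-1$ and $0$.

For large $n$ the iterated Frobenius kills $G[p]$, so it factors through $p$ and induces zero on $\omega$. The fibre is then $\omega(Q)\oplus\omega(Q^{(p^n)})[-1]$. It follows that $\omega(Q)$ is perfect and that $H^0(\omega(Q^{(p^n)}))=0$. The latter module is a Frobenius pullback of the finite module $H^0(\omega(Q))$, which therefore vanishes too. This proves the claim.

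By \eqref{hodgeP} and Lemma \ref{nak}(ii), $\cP(Q)$ is a display with weights in $\{0,1\}$. Nilpotence can be checked over algebraically closed fields. There a display that is not nilpotent has a nonzero \'etale direct summand. Such a summand has level $\geq1$, which is excluded by \eqref{adj}. \qed

\subsection{Proof of Theorem \ref{geometry}(a)}

The complex $M(X)$ is complete, since $V$ followed by restriction is nilpotent on each $W_n\Omega^i$.

For a smooth $R$-algebra $B$, let $\cN_n(B)$ be the truncated Nygaard complex. In weight $r$ its terms are $(W_{n-1}\Omega^i_{B/R})_{[F]}$ for $i<r$ and $W_n\Omega^i_{B/R}$ for $i\geq r$. It is a complex of $S^{(n)}$-modules of finite level. Restriction and the projections \eqref{proj} give maps
\begin{equation}\label{local}
\begin{aligned}
\cN_{n+1}(B)\Lt_{S^{(n+1)}}S^{(n)}&\to\cN_n(B),\\
\cN_n(B)\Lt_{S^{(n)}}R&\to\bigoplus_r\Omega^r_{B/R}(-r)[-r].
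\end{aligned}
\end{equation}
We claim that they are quasi-isomorphisms if $B$ is \'etale over a polynomial algebra $A$.

First let $B=A$. We use the basic Witt differentials $e(\xi,k,\pi)$ of \cite{LZ04}, where $k$ is a multi-exponent and $\pi=(I_0,\dots,I_l)$ is a partition of its support. Let $k$ be integral and not divisible by $p$, and let $I_0\neq\emptyset$. Put $e=e(1,k,\pi)$ and $\pi'=(\emptyset,I_0,\dots,I_l)$. By \cite{LZ04}, Propositions 2.5 and 2.6,
\begin{align*}
V^ma\,e&=e({}^{V^m}\!a,k/p^m,\pi), & aF^me&=e(a,p^mk,\pi),\\
dV^ma\,e&=e({}^{V^m}\!a,k/p^m,\pi'), & aF^mde&=e(a,p^mk,\pi').
\end{align*}
Every basic Witt differential with nonzero exponent occurs in this list for exactly one $e$. By \cite{LZ04}, Proposition 2.17, the complex $W_n\Omega_{A/R}$ is therefore the direct sum of $W_n(R)$ and of one twist of $\cR/(V^n\cR+dV^n\cR)$ for each $e$. This decomposition respects $F$, $V$, $d$ and restriction.

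The calculation in Proposition \ref{free} applies unchanged to these quotients. It shows that $\cN_n(A)$ is the sum of $S^{(n)}$, of an acyclic complex, and of one shifted twist of $K\otimes_SS^{(n)}$ for each $e$. Together with \eqref{R1}, this proves the claim for $A$.

For \'etale $B$ we follow the proof of \cite{LZ04}, Theorem 3.5. Choose $m$ with $p^mW_{n+1}(R)=0$. Let $W_{m+n+1}(A)$ act on $W_{n+1}\Omega_{A/R}$ through $F^m$, on the lower levels through further restriction, and on the twisted terms through one more $F$. Since $dF^m=p^mF^md$, this action commutes with the differentials. It also commutes with the action of $S$ and with the maps \eqref{local}. By \cite{LZ04}, Proposition 1.7 and Appendix, the maps for $B$ are obtained from those for $A$ by base change along the \'etale map $W_{m+n+1}(A)\to W_{m+n+1}(B)$. This map is flat, so the claim follows.

Now cover $X$ by finitely many such affine schemes and form \v{C}ech complexes. We obtain a tower as in Lemma \ref{nak}(iii), with limit $N(X)$. Its reduction is $\bigoplus_rR\Gamma(X,\Omega^r_{X/R})(-r)[-r]$, which is perfect. Hence $N(X)$ is perfect with this reduction, and $M(X)$ is coherent by Theorem \ref{main}(b). The base change map for $N(X)$ is an isomorphism on reductions, hence an isomorphism by Lemma \ref{nak}(i). \qed

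\subsection{Proof of Theorem \ref{geometry}(b)}

\begin{Lemma}\label{rank}
Let $R$ be reduced and noetherian, and let $Q$ be a Cartier complex with $Q/V$ perfect. Assume that the geometric fibres of $\omega=\omega(Q)$ have cohomology of finite total dimension, and that the dimension in each degree does not depend on the point. Then every $H^j(\omega)$ is finite projective, and almost all of them vanish.
\end{Lemma}

\begin{proof}
Here $pR=0$. Let $\Fr$ be the Frobenius of $R$, and put $\UU_n=\bigoplus_{m<n}Re_m$ and $\omega_n=\UU_n\Lt_{\EE}Q$. By \eqref{U} we have $\UU/\UU_n\cong\Fr^{n*}\UU$ as bimodules. This gives triangles
\[
\omega_n\to\omega\xrightarrow{f^n}\Fr^{n*}\omega,\qquad \omega=\varinjlim\omega_n ,
\]
where $f^n$ is the $n$-th iterate of $f=f^1$. The bimodule $\UU_1$ is the cokernel of the injection $\Fr^*(\EE/V\EE)\to\EE/V\EE$ given by left multiplication by $F$. So $\omega_1$ is perfect, and hence so is every $\omega_n$.

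Let $h\geq1$ bound the total dimension of the cohomology of the fibres $\omega_s$. Since $\varinjlim\Fr^{n*}\omega_s=0$, the map $f$ is nilpotent on this cohomology, and so $f^h$ is zero on it. For $n\geq h$ we get exact sequences
\[
0\to H^{j-1}(\Fr^{n*}\omega_s)\to H^j(\omega_{n,s})\to H^j(\omega_s)\to0 .
\]
The middle term has constant dimension. As $R$ is reduced, the modules $H^j(\omega_n)$ are finite projective and commute with base change. For $n'\geq n+h$, the transition map from $n$ to $n'$ is zero on the left term and the identity on the right term. So $H^j(\omega_n)\to H^j(\omega_{n'})$ has constant rank $\dim H^j(\omega_s)$. Along the sequence $n=h,2h,3h,\dots$, the images of the transition maps are therefore direct summands of this rank, and each maps isomorphically onto the next. Their colimit is $H^j(\omega)$.
\end{proof}

We may assume that $\operatorname{Spec}R$ is connected. First consider a geometric fibre. Each $H^j(X_s,W\Omega^i)$ is a finite free Dieudonn\'e module with $V$ topologically nilpotent, so $\cN(H^j(X_s,W\Omega^i))$ is a nilpotent display. By Section 2.4 and \eqref{sod}, it follows that $\Ind(M(X_s)^i)=M(X_s)^i$. By \eqref{split}, the filtration of $N(X_s)$ splits, and its Cartier complexes are the $M(X_s)^i$.

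Let $h_{ij}$ be the rank of $H^j(X_s,W\Omega^i)$, and let $g_{ij}(s)$ be the dimension of its quotient by $V$. Then
\[
\dim H^j(X_s,\Omega^i)=g_{ij}(s)+h_{i-1,j+1}-g_{i-1,j+1}(s).
\]
The sum of these numbers over $i+j=n$ is constant, and each is upper semicontinuous. So each is constant, and by induction on $i$ the $g_{ij}$ are constant. Thus the fibres of $Q_i/V$ and $\omega(Q_i)$ have cohomology of constant finite dimension.

We now show by induction on $i$ that $\cP(Q_i)$ is a sum of shifted nilpotent displays. By induction $N(X)/\Fil_{i-1}$ is perfect. Its reduction in weight $i$ is a shift of $Q_i/V$, which is therefore perfect. By Lemma \ref{rank} and \eqref{hodgeP}, the reduction of $\cP(Q_i)$ to $R_{\red}$ is perfect with projective cohomology. By Lemma \ref{nak}(ii), $\cP(Q_i)$ is represented by a bounded complex $L_i$ of finite projective modules whose differential $\partial$ vanishes after $\otimes_SR_{\red}$.

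A bounded complex of projective modules with projective cohomology is the sum of its cohomology and a contractible complex. Apply this to $L_i$ over the Witt frame of a geometric point $s$. The contractible summand has zero differential after reduction to $k(s)$, so it vanishes. Hence $\partial=0$ over the Witt frame of every geometric point, and so over the Witt frame of $R_{\red}$.

Represent $\varphi$ by a chain map $L_i^\sigma\to L_i^\tau$. It is termwise an isomorphism at every geometric point, hence termwise an isomorphism. So the terms $L_i^j$ are displays, and $\partial$ is a morphism of displays. They are nilpotent, because their fibres are. By Theorem \ref{slopes}(b), $\partial$ corresponds to homomorphisms of $p$-divisible groups that vanish modulo a nilpotent ideal. These are zero by rigidity (\cite{Kat81}, Lemma 1.1.3). This completes the induction.

Put $\Phi^{i,j}=BT(L_i^j)$. Its Cartier module is $H^j(Q_i)$. The assertions on base change and fibres follow from Theorem \ref{slopes}(a), and $Q_0=M(X)^0=R\Gamma(X,W\mathcal{O}_X)$. For large $i$ the perfect gauge $N(X)/\Fil_i$ has zero fibres, so it vanishes.

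Thus $N(X)$ is represented by $L=\bigoplus_iL_i(-i)[-i]$, with a differential $\partial$ that preserves the filtration and vanishes on its quotients. The filtration splits at geometric points, so $\partial^\tau$ and $\partial^\sigma$ vanish there. Assume that the crystalline cohomology is projective. Then $L^\tau$ and $L^\sigma$ have projective cohomology, and the argument with the contractible summand gives $\partial^\tau=\partial^\sigma=0$. The map $(\tau,\sigma):S_r\to W\times W$ is injective for every $r$, so $\partial=0$. Hence $H^n(N(X))=L^n$ is a display, and the $H^n(\Fil_i)$ are subdisplays with quotients $L_i^{n-i}(-i)$. \qed

\subsection{Proof of Theorem \ref{geometry}(c)}

For an ordinary geometric fibre, each $H^j(X_s,W\Omega^i)$ is finitely generated and $F$ is bijective on it (\cite{IR83}, IV.4.13). It is therefore of the form $\Lambda\otimes_{\ZZ_p}W(k(s))$ for a finitely generated $\ZZ_p$-module $\Lambda$. So $M(X_s)^i$ lies in the triangulated category generated by the Cartier module $W(k(s))$. The gauge of this module is the unit display, which is nilpotent of weight $0$. Hence $\Ind(M(X_s)^i)=M(X_s)^i$ and $\omega(M(X_s)^i)=0$. By \eqref{split}, the $M(X_s)^i$ are the Cartier complexes of $N(X_s)$.

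It follows that all fibres of $\omega(Q_i)$ vanish. Over a noetherian ring, a complex whose derived fibres all vanish is zero (\cite{Nee92}, Lemma 2.12). So $\omega(Q_i)=0$ for all $i$. Then \eqref{hodgeP} and part (a) give $Q_i/V=R\Gamma(X,\Omega^i_{X/R})$, and $\cP(Q_i)$ is perfect of weight $0$ by Lemma \ref{nak}.

By the last assertion of Theorem \ref{main}(b), $\Ind Q_i$ is concentrated in grading $0$. Applying \eqref{split} repeatedly, we get $Q_i=M(X)^i$ and $M(X)=\bigoplus_iM(X)^i(-i)$. Finally, $\cN(Q_i)=\cP(Q_i)$ is represented by a bounded complex of finite projective modules generated in weight $0$. So its part of weight $0$, which is $Q_i$, is perfect over $W$, and $\cN(Q_i)=Q_i\Lt_WS$. Under this identification the isomorphism $\varphi$ is the linearization of $F$. \qed

\begin{Remark}
Part (c) fails for Hodge--Witt fibres, which is why (b) is stated in terms of the $Q_i$. Let $X$ be the constant deformation over $k[\varepsilon]$ of a supersingular elliptic curve over a perfect field $k$. For $x\in H^1(X_k,W\mathcal{O})$ we have $Fx=Vx'$ for some $x'$. So for $\xi\in W(\varepsilon k)$,
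\[
{}^V\!\xi\,x=V\xi Fx=V^2\,{}^F\!\xi\,x'=0 .
\]
Hence $H^1_{\cris}(X/W(k[\varepsilon]))\to H^1(X,W\mathcal{O}_X)$ misses $V[\varepsilon]x$ when $x$ is a $V$-basis. The slope spectral sequence therefore does not degenerate at $E_1$.
\end{Remark}

\appendix
\section{Appendix}

We collect here the definitions and standard facts used above. For graded objects, $N(-i)_r=N_{r-i}$.

\begin{Def}\label{frame}
The \emph{Witt frame} \cite{Lau18} is the graded $W$-algebra $S$ generated by $t$ in weight $-1$ and by symbols $\langle b\rangle$ in weight $1$, additive in $b\in W$, subject to
\[
a\langle b\rangle=\langle{}^F\!a\,b\rangle,\qquad t\langle b\rangle={}^V\!b,\qquad \langle b\rangle\langle c\rangle=\langle bc\rangle u,\quad\text{where }u=\langle1\rangle .
\]
Thus $S_r=Wt^{-r}$ for $r\leq0$, and $S_r=\{\langle b\rangle u^{r-1}\}\cong W_{[F]}$ for $r\geq1$. The quotient of $S$ by all elements of nonzero weight is $R$. There are ring maps $\tau,\sigma:S\to W$ with
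\[
\tau(a)=a,\quad\tau(t)=1,\quad\tau\langle b\rangle={}^V\!b,\qquad\quad
\sigma(a)={}^F\!a,\quad\sigma(t)=p,\quad\sigma\langle b\rangle=b .
\]
They identify $W$ with the parts of weight $0$ of $S[1/t]$ and $S[1/u]$. So base change along them is exact on graded modules, and is given by $N^\tau=\varinjlim(N_r,t)$ and $N^\sigma=\varinjlim(N_r,u)$.
\end{Def}

\begin{Def}\label{gauge}
A complex $N$ of graded $S$-modules has \emph{level $\geq a$} if $t:N_r\to N_{r-1}$ is a quasi-isomorphism for $r\leq a$. It has \emph{level $\leq b$} if $u:N_r\to N_{r+1}$ is a quasi-isomorphism for $r\geq b$. If both hold it has level $[a,b]$, and we say that it has finite level. The complexes of level $\geq a$ are generated under colimits and shifts by the $S(-j)$ with $j\geq a$, because such a complex vanishes if it does so in all weights $\geq a$.

A \emph{gauge} is a complex $N$ of finite level together with an isomorphism $\varphi:N^\sigma\to N^\tau$ in $D(W)$. Gauges form a stable $\infty$-category, with
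\begin{equation}\label{hom}
\RHom(N,N')=\fib\Bigl(\RHom_S(N,N')\xrightarrow{\ f\mapsto\varphi'f^\sigma-f^\tau\varphi\ }\RHom_W(N^\sigma,N'^\tau)\Bigr).
\end{equation}
After replacing $N$ by a K-projective complex, we may take $\varphi$ to be a chain map. We write $\tau_r:N_r\to N^\tau$ for the canonical map, and $\varphi_r$ for the composite $N_r\to N^\sigma\to N^\tau$. A gauge is \emph{$p$-complete} if every $N_r$ is derived $p$-complete. Its \emph{reduction} is $N\Lt_SR$, and its \emph{weights} are those in which the reduction is nonzero.

A \emph{display} is a gauge given by a finite projective graded $S$-module in degree $0$. By \cite{Lau18}, the displays with weights $\geq0$ are equivalent to the displays of \cite{LZ07}.
\end{Def}

\begin{Def}\label{nygaard}
Let $M$ be a graded $\cR$-module with gradings in $[a,b]$. The generators of $S$ act on the term $M^i$ of $\cN^rM$ as follows:
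\[
\begin{array}{c|cccc}
 & i>r & i=r & i=r-1 & i<r-1\\ \hline
t & 1 & 1 & V & p\\
\langle b\rangle & {}^V\!b & bF & b & b
\end{array}
\]
These are the maps of \cite{LZ07}. The relations of $S$ follow from those of $\EE$. The operators commute with the differentials because $FdV=d$, $Vd=pdV$ and $dVbF={}^V\!b\,d$. Both $\cN(M)^\sigma$ and $\cN(M)^\tau$ are the complex $(M,d)$, and $\varphi$ is the identity. Thus $\cN(M)$ is a gauge of level $[a,b+1]$.

The functor $\cN$ is exact, and it extends to complexes by totalization. The exact truncation $M\mapsto M^{\geq a}/M^{>b}$ identifies Raynaud complexes with gradings in $[a,b]$ with the derived category of modules with gradings in $[a,b]$. So $\cN$ is defined on all Raynaud complexes.
\end{Def}

\begin{Remark}\label{complete}
Completeness is meant in the derived sense. A complex is $p$-complete if and only if its cohomology groups are. A $p$-complete complex lies in $D^{\leq e}$ if the cone of $p$ on it does. If $\psi$ is an endomorphism of a $p$-complete abelian group $A$, then $1-p\psi$ is bijective, since it is the identity on $A/pA$ and on $A[p]$.

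A complete Cartier complex $Q$ is the limit of the cones of the $V^n$. On $H^j(Q)$, the kernel of $V$ is killed by $p$ and the cokernel is an $R$-module. So the cohomology of each cone is killed by a power of $p$, and $Q$ is $p$-complete. Moreover $p^kV$ is nilpotent on the cohomology of each cone, so $\Rlim(Q,p^kV)=0$ for all $k\geq0$.
\end{Remark}

\begin{Remark}\label{zink}
The $V$-adic completion $\widehat\EE$ is the $p$-typical Cartier ring. Commutative formal Lie groups over $R$ are equivalent to the $V$-adically complete modules $Q$ with $V$ injective and $Q/VQ$ finite projective. If $Q/VQ$ is free, the structure equations give the resolution used in Section 2.4 (\cite{Zin84}, Chapter IV).

A display $P$ with weights in $\{0,1\}$ is the same as a $3n$-display $(P_0,P_1,\varphi_0,\varphi_1)$ in the sense of \cite{Zin02}. There is a unique linear map $V^\sharp:P_0\to W\otimes_{F,W}P_0$ with $V^\sharp(\varphi_0x)=p\otimes x$ and $V^\sharp(\varphi_1y)=1\otimes ty$. The display is \emph{nilpotent} if some iterate of $V^\sharp$ vanishes modulo $VW+pW$. Zink's formal group $BT(P)$ has Cartier module
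\[
\widehat\EE\otimes_WP_0\big/\bigl(F\otimes x-1\otimes\varphi_0x,\ V\otimes\varphi_1y-1\otimes ty\bigr),
\]
and it is $p$-divisible if $P$ is nilpotent (\cite{Zin02}, \S3.1). These are the only properties of $BT$ that we use.
\end{Remark}

\end{document}
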